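\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{question}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C_p}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
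\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}

\title{On convergent eigenvector expansions in $p$-adic Banach representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fresnel and de Mathan proved that every continuous $\C$-valued function on $\Z_p$ is a uniformly convergent series of smooth characters. We prove non-commutative versions of this theorem. The first is a spectral theorem: given commuting endomorphisms of an admissible Banach representation of a $p$-adic Lie group, every vector is, over $\C$, a convergent sum of generalized eigenvectors of bounded order. It applies to the completed cohomology of every reductive group, in every degree. For $\GL_2$ we obtain expansions with classical terms. Under a residual hypothesis, every $p$-adic cusp form is, away from the level, a uniformly convergent series of newforms of weight two. The proofs use a flattening theorem for Iwasawa modules and the boundary of weight space.
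\end{abstract}

\tableofcontents

\section{Introduction}
Let $f:\Z_p\to\C$ be continuous. There is no $\C$-valued Haar measure, so $f$ has no Fourier coefficients. Nevertheless, Fresnel and de Mathan \cite{FdM} proved that it has a Fourier series:
\[f(a)=\sum_{\zeta\in\mu_{p^\infty}}c_\zeta\,\zeta^a,\qquad c_\zeta\to0 .\]
This is much stronger than the density of the span of the characters. For instance, if $\lvert u-1\rvert<1$ and $u$ is not a root of unity, the functions $u^{na}$, $n\in\Z$, span a dense subspace, but their convergent sums are all locally analytic. Ophir \cite{Op} explained this difference in terms of the local maximality of norms, and recovered the theorem of Fresnel and de Mathan from his rigidity theorem for the sup norm. Berger \cite{Be} interpreted it as a maximum principle on the open disc, and extended it to Lubin--Tate groups.

The space $C(\Z_p)$ is the simplest infinite dimensional admissible Banach representation. It is also, essentially, the space of $p$-adic automorphic forms on $\GL_1$. We ask whether such a spectral decomposition exists in general. The answer is positive (Theorem \ref{thm_spectral}).

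\begin{theorem*}
Let $\Pi$ be an admissible Banach representation of a $p$-adic Lie group, with a commuting family of continuous endomorphisms. Then every vector of $\Pi\widehat\otimes\C$ is a convergent sum of simultaneous generalized eigenvectors, whose orders are bounded independently of the vector.
\end{theorem*}

Thus every class in the completed cohomology of a reductive group is a convergent sum of generalized Hecke eigenclasses. No Galois representations are needed, and the Hecke algebra is not assumed to be noetherian.

The theorem of Fresnel and de Mathan also says that the eigenvectors can be chosen \emph{classical}, that is, of finite order. We prove the analog for $\GL_2$ (Theorems \ref{thm_smooth} and \ref{thm_modular}). Here is a special case.

\begin{theorem*}
Let $\tau$ be Ramanujan's function and $p=17$. There are newforms $f_i$ of weight two and $p$-power level, and $c_i\in\C$ tending to zero, such that $\tau(n)=\sum_i c_i\,a_n(f_i)$ for all $n$ prime to $p$.
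\end{theorem*}

The earlier results that we know concern the existence or the density of eigenvectors. Dospinescu and Schraen \cite{DS} proved Schur's lemma for admissible representations. Classical forms are dense, in several senses, by work of Hida \cite{Hi}, Gouv\^ea--Mazur \cite{GM98}, Emerton \cite{Em11} and Emerton--Pa\v sk\=unas \cite{EP}. These results give no control of the denominators caused by congruences between eigenforms, which is the issue here. Gouv\^ea and Mazur \cite{GM95} asked a different expansion question, about overconvergent forms of one weight and the compact operator $U_p$; see also \cite{Lo}.

The proofs use two ideas from elsewhere. For the spectral theorem we adapt the local flattening of Hironaka, Lejeune-Jalabert and Teissier \cite{HLT} to modules over non-commutative Iwasawa algebras. For $\GL_2$ we use the estimates of Liu, Wan and Xiao \cite{LWX} at the boundary of weight space. They give families of bounded rank, to each of which we can apply the theorem of Fresnel and de Mathan.

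\subsection*{List of notation}
\begin{itemize}
\item[] $\Pi_{\C}$ - The completed tensor product $\Pi\widehat\otimes_{\Q_p}\C$.
\item[] $M^\vee$ - The space of continuous $\Z_p$-linear maps from a profinite $\Z_p$-module $M$ to $\C$, with the sup norm.
\item[] $A^J$ - The product of copies of $A$ indexed by $J$, with the product topology.
\item[] $\m_A$, $\n_A$ - The maximal ideal of a local ring, and the nilradical of a commutative ring.
\item[] $\Gamma$, $I$ - The group $1+p\Z_p$, and the pro-$p$ Iwahori subgroup $\mat{\Gamma}{\Z_p}{p\Z_p}{\Gamma}$ of $\GL_2(\Q_p)$.
\end{itemize}

\section{A reminder on admissible representations and modular curves}

\subsection{Admissible representations}
Every $p$-adic Lie group has a uniform open subgroup $K$. The ring $\Lambda=\Z_p[[K]]$ is local and noetherian, and the graded ring of $\F_p[[K]]$ for the augmentation ideal is a polynomial ring \cite{DDMS}. A Banach representation $\Pi$ over $\Q_p$ is admissible if $\Pi=\Hom_{\rm cont}(M,\Q_p)$ for a finitely generated $\Lambda$-module $M$ without $p$-torsion. In that case $\Pi_{\C}=M^\vee$, and the continuous $K$-endomorphisms of $\Pi$ are the transposes of the elements of $\End_\Lambda(M)[1/p]$ \cite{ST}. The ring $\End_\Lambda(M)$ is profinite and acts continuously on $M$.

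\begin{thm}[Fresnel--de Mathan \cite{FdM}; see also \cite{Op,Be}]\label{thm_FdM}
Let $\epsilon>0$ and $j\ge0$. Every $f\in C(\Z_p,\C)$ can be written as $\sum_\zeta c_\zeta\zeta^a$, where $\zeta$ runs over $\mu_{p^\infty}\setminus\mu_{p^j}$, $c_\zeta\to0$ and $\lvert c_\zeta\rvert\le(1+\epsilon)\norm f$.
\end{thm}
The usual statement allows all $\zeta\in\mu_{p^\infty}$. To remove $\mu_{p^j}$, write $f(a)=g(a+p^j)-g(a)$ with $\norm g=\norm f$ and expand $g$.

\subsection{Completed cohomology of modular curves}\label{sec_modular}
Let $p$ be odd and let $S$ be a finite set of primes containing $p$. Let $\bar\rho:G_{\Q}\to\GL_2(\overline\F_p)$ be modular and unramified outside $S$. Denoting the mod $p$ cyclotomic character by $\omega$, we assume:
\begin{equation}\label{hyp}
\bar\rho\text{ is irreducible, and }(\bar\rho|_{G_{\Q_p}})^{\rm ss}\text{ is not a twist of }1\oplus1\text{ or of }1\oplus\omega.
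\end{equation}
Consider the $\Z_p$-algebras generated by the Hecke operators away from $S$ on weight two cusp forms whose level is supported on $S$. Let $\TT$ be the inverse limit of their local factors at $\bar\rho$. It is a reduced complete noetherian local ring, flat over $\Z_p$. A \emph{point} of $\TT$ is a continuous homomorphism $\TT\to\overline\Q_p$. We call it \emph{classical} if it comes from a newform of weight two.

Let $\Pi$ be the $\bar\rho$-part of the completed $H^1$ of the modular curves, at a sufficiently small tame level supported on $S$. It is a unitary representation of $\GL_2(\Q_p)$, and $\TT$ acts continuously on its unit ball by endomorphisms. We use two results of Emerton.
\begin{enumerate}
\item[(E1)] The unit ball of $\Pi$ is isomorphic to $C(I,\Z_p)^t$ as a representation of $I$, for some $t$. The smooth vectors of $\Pi$ form the $\bar\rho$-part of the classical cohomology \cite[\S5.3]{Em11}.
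\item[(E2)] Every point of $\TT$ has a non-zero eigenvector in $\Pi_{\C}$ \cite[Theorem 1.2.1]{Em11}.
\end{enumerate}
In (E2) one tame level serves for all the points, because the lifts of $\bar\rho$ that are unramified outside $S$ have bounded prime-to-$p$ conductor \cite{Ca}.

\section{Representing sets}
All the Banach spaces in this section are over $\C$, with norms taking values in $\lvert\C\rvert$.

\begin{defn}
Let $E$ be a Banach space and $\Sigma\subset E$ a subset stable under scalar multiplication. We say that $\Sigma$ \emph{represents $E$ with constant $c$} if every $v\in E$ is a convergent sum $\sum_i v_i$ with $v_i\in\Sigma$ and $\norm{v_i}\le c\norm v$.
\end{defn}
Expansions can be substituted in one another, and then the constants multiply. The next two lemmas are a variant of Ophir's passage from locally maximal norms to strongly cyclic vectors \cite[\S3]{Op}.

\begin{lem}\label{lem_approx}
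Let $X$ be a subset of the unit ball of $E$ whose $\OO_{\C}$-span is dense in that ball, and let $0<\theta<1$. Assume that each element of $X$ is within distance $\theta$ of a finite sum of vectors of $\Sigma$ of norm at most $c$. Then $\Sigma$ represents $E$ with constant $c$.
\end{lem}
\begin{proof}
The assumption passes to $\OO_{\C}$-linear combinations and to limits, so it holds on the unit ball. Given $v$, rescale it, approximate it, and repeat with the error. The terms produced at the $n$-th step have norm at most $c\theta^{n-1}\norm v$.
\end{proof}

\begin{lem}\label{lem_dual}
Let $E$ be of countable type and $X$ a subset of its unit ball. Assume that $\norm F\le c\sup_{x\in X}\lvert F(x)\rvert$ for every continuous functional $F$. Then $\C\cdot X$ represents $E$ with constant $2c$.
\end{lem}
\begin{proof}
Let $D$ be the unit ball and $H$ the $\OO_{\C}$-span of $X$. Choose $b\ne0$ with $\lvert b\rvert\le1/(4c)$. The gauge $\norm\cdot'$ of $H+bD$ is a norm equivalent to $\norm\cdot$, and is at most $1$ on $X$. Hence the dual norms satisfy $\norm F\le c\norm F'$. A space of countable type has a $\delta$-orthogonal basis for every $\delta<1$ \cite[\S2.7]{BGR}, so $\norm v'=\sup_{F\neq 0}\lvert F(v)\rvert/\norm F'\le c\norm v$. Thus $D\subset aH+abD$ whenever $c<\lvert a\rvert\le2c$, and Lemma \ref{lem_approx} applies.
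\end{proof}

\begin{defn}
A continuous map $f:M\to N$ of profinite $\Z_p$-modules without $p$-torsion is \emph{bounded below} if it is injective and the $p$-power torsion of its cokernel has finite exponent.
\end{defn}
This property is stable under composition. It holds if $f$ is injective modulo $p$. It also holds if $f$ is an injective map of finitely generated modules over a noetherian $\Z_p$-algebra.

\begin{lem}\label{lem_below}
If $f:M\to N$ is bounded below and $\Sigma$ represents $N^\vee$, then $\Sigma\circ f$ represents $M^\vee$.
\end{lem}
\begin{proof}
Let $p^a$ kill the torsion of the cokernel, and put $N'=\{\nu\in N\mid p^a\nu\in f(M)\}$. The profinite module $N/N'$ has no $p$-torsion, so it is projective and $N'$ is a topological direct summand. This gives a continuous $r:N\to M$ with $rf=p^a$. Any $v\in M^\vee$ therefore lifts to $p^{-a}v\circ r\in N^\vee$, of norm at most $p^a\norm v$.
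\end{proof}

\section{The main results}
Let a commutative algebra $R$ act on a $\C$-vector space. A vector $v$ is a \emph{generalized eigenvector of order at most $m$} if there is a character $x:R\to\overline\Q_p$ such that
\[(r_1-x(r_1))\cdots(r_m-x(r_m))\,v=0\qquad\text{for all }r_1,\dots,r_m\in R.\]

\begin{thm}[Spectral theorem]\label{thm_spectral}
Let $\Pi$ be an admissible Banach representation of a $p$-adic Lie group, and let $\mathcal T$ be a commutative $\Q_p$-algebra of continuous equivariant endomorphisms of $\Pi$. There exist $m$ and $c$ such that the generalized eigenvectors of $\mathcal T$ of order at most $m$ represent $\Pi_{\C}$ with constant $c$.
\end{thm}

Completed cohomology is admissible \cite{Em06}, so we obtain the following.

\begin{cor}\label{cor_cohomology}
Fix a connected reductive group over $\Q$, a tame level $K^p$ and a degree $i$. There exist $m$ and $c$ such that every $v\in\widetilde H^i(K^p)_{\C}$ is a convergent sum of generalized eigenvectors of the unramified Hecke operators, of order at most $m$ and of norm at most $c\norm v$.
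\end{cor}

For $\GL_2(\Q_p)$ there are expansions with smooth terms and the best possible constant.

\begin{thm}\label{thm_smooth}
Let $p$ be odd. Let $\Pi$ be a unitary Banach representation of $\GL_2(\Q_p)$ which is isometrically isomorphic to $C(I,\Q_p)^t$ as a representation of $I$. Let $\Sigma$ be the union of the subspaces of $\Pi_{\C}$ that consist of smooth vectors, have dimension at most $2pt$, and are stable under all continuous $\GL_2(\Q_p)$-endomorphisms of $\Pi$. Then $\Sigma$ represents $\Pi_{\C}$ with constant $1+\epsilon$, for every $\epsilon>0$.
\end{thm}

Let $\TT$ be as in \S\ref{sec_modular}. The dual of $\TT^\vee$ is the Banach algebra $\TT_{\C}$ whose unit ball is $\varprojlim_n(\TT/\m_\TT^n\otimes\OO_{\C})$. Every point $x$ extends to a character $F\mapsto F(x)$ of $\TT_{\C}$.

By a \emph{$p$-adic cusp form of type $\bar\rho$} we mean a uniform limit of $q$-expansions of forms in the $\bar\rho$-parts of the spaces $S_2(\Gamma_1(N),\C)$, with $N$ supported on $S$. This includes the $\bar\rho$-part of Katz's space of cuspidal $p$-adic modular functions, and in particular forms of every weight \cite{Hi}.

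\begin{thm}\label{thm_modular}
Assume \eqref{hyp}.
\begin{enumerate}
\item For $F\in\TT_{\C}$, the supremum of $\lvert F(x)\rvert$ over all points equals the supremum over the classical points.
\item The multiples of the classical points represent $\TT^\vee$.
\item There is a constant $c$ with the following property. For every $p$-adic cusp form $f$ of type $\bar\rho$ there are weight two newforms $f_i$ of type $\bar\rho$, and $c_i\to0$ with $\lvert c_i\rvert\le c\sup_n\lvert a_n(f)\rvert$, such that
\[a_n(f)=\sum_i c_i\,a_n(f_i)\qquad\text{for all $n$ prime to }S.\]
\end{enumerate}
\end{thm}
The example in the introduction is the case $S=\{17\}$, $f=\sum\tau(n)q^n$. There $\bar\rho$ is irreducible, and its restriction to $G_{\Q_{17}}$ either is irreducible or has inertial characters $1$ and $\omega^{11}$.

Theorem \ref{thm_spectral} will follow from a structure theorem for Iwasawa modules.

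\begin{defn}
Let $M$ be a profinite $\Z_p$-module without $p$-torsion, with a continuous action of a commutative profinite $\Z_p$-algebra $R$. The pair $(M,R)$ is \emph{standard} if $R$ has a closed subring $B=\Z_p[[X_1,\dots,X_s]]$ such that:
\begin{enumerate}
\item $\n_R$ is nilpotent, and $R/\n_R$ is a domain which is finite over $B$;
\item there is a $B$-linear map $M\to B^J$ which is bounded below, for some set $J$.
\end{enumerate}
\end{defn}

\begin{thm}[Flattening]\label{thm_flat}
Let $K$ be uniform, $M$ a finitely generated $\Z_p[[K]]$-module without $p$-torsion, and $R$ a closed commutative subalgebra of $\End_{\Z_p[[K]]}(M)$. There are finitely many standard pairs $(M_i,R_i)$, continuous homomorphisms $R\to R_i$, and an $R$-linear map $M\to\bigoplus_iM_i$ which is bounded below.
\end{thm}

\section{Proofs of the main results}
Theorems \ref{thm_flat} and \ref{thm_smooth} are proved in Sections \ref{sec_flat} and \ref{sec_smooth}. Here we deduce the other results from them.

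\subsection{Proof of Theorem \ref{thm_spectral}}

\begin{prop}\label{prop_standard}
Let $(M,R)$ be standard, with $\n_R^m=0$. Then the generalized eigenvectors of $R$ of order at most $m$ represent $M^\vee$.
\end{prop}
\begin{proof}
Choose $\theta\in R$ whose image generates the fraction field of $R/\n_R$ over that of $B$. Since $B$ is normal, the minimal polynomial $P$ of this image has coefficients in $B$. Its discriminant $\Delta$ is non-zero, and $\Delta R\subset B[\theta]+\n_R$. Let $\norm\Delta$ be the Gauss norm and put
\[Y=\{y\in\overline\Q_p^{\,s}\ \mid\ \lvert y_i\rvert<1\text{ for all }i,\ \ \lvert\Delta(y)\rvert\ge\norm\Delta/2\}.\]

The dual of $B^\vee$ is the space of power series $F$ with bounded coefficients. For $\rho\in p^{\Q}$, $\rho<1$, there is an algebraic point $y$ with all $\lvert y_i\rvert=\rho$ at which both $F$ and $\Delta$ attain their Gauss norms of radius $\rho$. If $\rho$ is close to $1$ then $y\in Y$. Hence $\norm F=\sup_{y\in Y}\lvert F(y)\rvert$. By Lemma \ref{lem_dual}, the multiples of the evaluations at points of $Y$ represent $B^\vee$.

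The space $(B^J)^\vee$ is a completed direct sum of copies of $B^\vee$. By Lemma \ref{lem_below}, $M^\vee$ is therefore represented by the union of the eigenspaces $E_y$ of $B$, for $y\in Y$. It remains to decompose $E_y$ by projections whose norms are bounded independently of $y$.

The specialization $P_y$ has distinct integral roots $\theta_i$, and $P_y(\theta)^m=0$ on $E_y$. Put $Q_i(X)=P_y(X)/(X-\theta_i)$. The resultant of $(X-\theta_i)^m$ and $Q_i^m$ is $\pm Q_i(\theta_i)^{m^2}$, and $\lvert Q_i(\theta_i)\rvert\ge\lvert\Delta(y)\rvert$. Thus $E_y$ is the direct sum of the spaces $E_{y,i}=E_y\cap\ker(\theta-\theta_i)^m$, and the projections have norm at most $(2/\norm\Delta)^{m^2}$.

Since $(R/\n_R)[1/\Delta]=B[1/\Delta][X]/(P)$, the pair $(y,\theta_i)$ defines a character $x$ of $R$. On $E_{y,i}$ we have $\theta-\theta_i=P(\theta)Q_i(\theta)^{-1}$, and $P(\theta)\in\n_R$. It follows that each $r-x(r)$ acts on $E_{y,i}$ as an element of $\n_R\otimes\C$. A product of $m$ such operators is zero.
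\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_spectral}]
Write $\Pi_{\C}=M^\vee$, and let $R$ be the closure of $\mathcal T\cap\End_\Lambda(M)$. Then $\mathcal T\subset R[1/p]$. Apply Theorem \ref{thm_flat}, Proposition \ref{prop_standard} and Lemma \ref{lem_below}.
\end{proof}

\subsection{Proof of Theorem \ref{thm_modular}}
\begin{proof}
Let $s(F)$ and $s_{\rm cl}(F)$ be the two suprema in (1). The map from $\TT$ to the sum of the $\TT/\mathfrak p$, over the minimal primes $\mathfrak p$, is bounded below. Each $\TT/\mathfrak p$ is finite and torsion free over a power series ring $B$, so it embeds in a finite free $B$-module. Hence $(\TT/\mathfrak p,\TT/\mathfrak p)$ is standard, with $m=1$. The eigenvectors in $\TT^\vee$ are the multiples of the points. By Proposition \ref{prop_standard} and Lemma \ref{lem_below}, there is $c$ such that
\begin{equation}\label{eq_uniform}
\norm F\le c\,s(F)\qquad\text{for all }F\in\TT_{\C}.
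\end{equation}

Let $\Pi$ be as in \S\ref{sec_modular} and put $D=2pt$. The unit ball of $\Pi$ modulo $p^n$ is a discrete $\TT$-module. Therefore $F\in\TT_{\C}$ acts on $\Pi_{\C}$, with norm at most $\norm F$. Let $V$ be one of the subspaces in Theorem \ref{thm_smooth}. By (E1), $\TT$ acts on $V$ through a classical Hecke algebra. So $F$ preserves $V$, and its eigenvalues on $V$ are values of $F$ at classical points. The Cayley--Hamilton theorem gives
\[\norm{F^Dv}\le s_{\rm cl}(F)\norm F^{D-1}\norm v\qquad(v\in V).\]
By Theorem \ref{thm_smooth} the same inequality holds for every $v\in\Pi_{\C}$. We apply it to the eigenvectors of (E2) and use \eqref{eq_uniform}:
\[s(F)^D\le s_{\rm cl}(F)\norm F^{D-1}\le c^{D-1}s_{\rm cl}(F)\,s(F)^{D-1}.\]
Thus $s(F)\le c^{D-1}s_{\rm cl}(F)$. Replacing $F$ by its powers removes the constant and proves (1). Part (2) follows from (1), \eqref{eq_uniform} and Lemma \ref{lem_dual}.

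For (3), the Hecke operators preserve the integrality of $q$-expansions. So $h\mapsto a_1(hf)$ is a uniform limit of continuous functionals on $\TT$, and has norm at most $\sup_n\lvert a_n(f)\rvert$. Expand it by (2) and evaluate at $T_n$.
\end{proof}

\section{Proof of Theorem \ref{thm_flat}}\label{sec_flat}
As in \cite{HLT}, we blow up the ideal of coefficients of the relations of $M$, and show that this decreases a fibre. Two additional points need care. The ring $R$ need not be noetherian, and we must retain only finitely many points of each blow-up while keeping the maps bounded below.

\subsection{Primary triples}
Put $\Lambda_n=\Lambda[[Y_1,\dots,Y_n]]=\Z_p[[K\times\Z_p^n]]$. A \emph{triple} $(M,A,R)$ consists of a non-zero finitely generated $\Lambda_n$-module $M$ without $p$-torsion, for some $n$, and closed commutative subalgebras $A\subset R$ of $\End_{\Lambda_n}(M)$ such that $A$ contains the operators $Y_j$. The triple is \emph{primary} if every element of $R$ is injective or nilpotent on $M$.

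In a primary triple the profinite rings $A$ and $R$ have no non-trivial idempotents, so they are local with finite residue fields. Their nilradicals are prime and do not contain $p$. Since $M$ is noetherian, $\n_RM=\n_0M$ for a finitely generated ideal $\n_0\subset\n_R$. Then $\n_R^aM=\n_0^aM$ for all $a$, so $\n_R$ is nilpotent, and hence closed. The \emph{fibre} of the triple is $M/\m_AM$. It is a finitely generated module over $k_A[[K]]$, where $k_A=A/\m_A$.

\begin{lem}\label{lem_primary}
Every triple has finitely many primary quotients $M_j$, equipped with the images of $A$ and $R$, such that $M\to\bigoplus M_j$ is bounded below.
\end{lem}
\begin{proof}
Consider the $R$-stable submodules $N\subset M$ such that $M/N$ has no $p$-torsion. By noetherianity, $0$ is a finite intersection of proper ones, none of which is the intersection of two strictly larger ones. Let $M_j$ be the corresponding quotients. The map $M\to\bigoplus M_j$ is injective, hence bounded below. For $r\in R$ and $a$ large, the kernel of $r^a$ on $M_j$ meets the $p$-saturation of $r^aM_j$ trivially. One of the two is therefore zero.
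\end{proof}

Let $(M,A,R)$ be primary, with fibre $F$. Choose a topological isomorphism $k_A^J\simeq F$ and lift it to a continuous $A$-linear map $\pi:A^J\to M$. This is possible because $A^J$ is projective among profinite $A$-modules, and $\pi$ is surjective by Nakayama's lemma. Let $\fa\subset\m_A$ be the ideal generated by all the coordinates of all the elements of $\ker\pi$. We call the triple \emph{terminal} if $\fa\subset\n_A$ for some choice of $\pi$.

\begin{lem}\label{lem_terminal}
If the triple is terminal, then $M/\n_AM\simeq(A/\n_A)^J$ and $A/\n_A$ is noetherian.
\end{lem}
\begin{proof}
The $\Lambda_n$-submodule $\n_AM$ is closed, so it equals $\pi(\n_A^J)$. As $\ker\pi\subset\n_A^J$, the first claim follows. An increasing chain of finitely generated ideals $\mathfrak b$ of $A/\n_A$ gives the chain of $\Lambda_n$-submodules $\mathfrak b(M/\n_AM)=\mathfrak b^J$, and so it is stationary.
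\end{proof}

\subsection{Blowing up}
\begin{prop}\label{prop_blowup}
Let $(M,A,R)$ be primary and not terminal, with fibre $F$. There are finitely many primary triples $(M',A',R')$, continuous homomorphisms $R\to R'$ taking $A$ into $A'$, and an $R$-linear map $M\to\bigoplus M'$ which is bounded below, such that each of these triples has the following properties.
\begin{enumerate}
\item $R'$ is topologically generated by $A'$ and the image of $R$.
\item The fibre of $M'$ is a quotient of $k_{A'}\otimes_{k_A}F$ by a non-zero submodule.
\item If $A$ is noetherian, then so is $A'$, and $\dim A'\le\dim A$. If moreover $A$ is a domain and the dimensions are equal, then $A'$ is a domain.
\end{enumerate}
\end{prop}
\begin{proof}
Choose coordinates $g_0,\dots,g_e$ of elements of $\ker\pi$ such that $\fa M=\sum g_iM$ and $g_0$ is not nilpotent. If $A$ is noetherian, we also arrange that they generate $\fa$. The Rees module $\cM=\bigoplus_{d\ge0}\fa^dM$ is a finitely generated graded module over the noetherian ring $\Lambda_n[Z_0,\dots,Z_e]$, where $Z_i$ has degree one and acts as $g_i$.

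\emph{Step 1: completions.} For each closed point $\q$ of $\mathbb P^e_{\F_p}$ fix $i$ with $Z_i(\q)\ne0$, and view $\q$ as a maximal ideal of $\Z_p[Z_j/Z_i:j\neq i]$. For a finitely generated graded module $\cN$, let $\cN_\q$ be the $\q$-adic completion of $\cN[1/Z_i]_0$. This is an exact functor, by the Artin--Rees lemma for centrally generated ideals. The completion of $\Z_p[Z_j/Z_i:j\neq i]$ is $W[[Y_{n+1},\dots,Y_{n+e}]]$, with $W$ finite and unramified over $\Z_p$. So $\cN_\q$ is finitely generated over $\Lambda_{n+e}$.

Let $Z(\cN)\subset\mathbb P^e_{\F_p}$ be the support of the coherent sheaf attached to $\cN/\m_{\Lambda_n}\cN$. By Nakayama's lemma, $\cN_\q\ne0$ if and only if $\q\in Z(\cN)$. In particular, the support can only decrease when we pass to a submodule. Again by Nakayama's lemma, if $Z(\cN)$ is empty then $\cN_d=0$ for large $d$.

\emph{Step 2: finitely many points suffice.} Take $\cN=\cM/p\cM$. For a finite set $Q$ of closed points, let $\cK_Q\subset\cN$ be the graded submodule whose degree $d$ part is the kernel of
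\[\cN_d\to\bigoplus_{\q\in Q}\cN_\q,\qquad \nu\mapsto(\nu/Z_i^d)_\q.\]
By exactness $(\cK_Q)_\q=0$ for $\q\in Q$. Choose $Q$ such that the closed set $Z(\cK_Q)$ is minimal. This set is empty, since otherwise adding one of its closed points to $Q$ would decrease it. Thus, for large $d$, the map $\fa^dM\to\bigoplus_{\q\in Q}\cM_\q$ is injective modulo $p$. The modules $\cM_\q$ have no $p$-torsion, by exactness. Composing with the injection $g_0^d:M\to\fa^dM$ gives an $R$-linear map $M\to\bigoplus_{\q\in Q}\cM_\q$ which is bounded below.

\emph{Step 3: the new triples.} Let $\q\in Q$ with $\cM_\q\ne0$, and put $g=g_i$. Then $g$ is not nilpotent, and
\[\cM[1/Z_i]_0=\sum_d g^{-d}\fa^dM\subset M[1/g].\]
The rings $R$ and $A[\fa/g]$ act on this module and on its completion $\cM_\q$, and $g$ is injective on both. Let $A_\q$ be the closure of the image of $A[\fa/g]$ in $\End_{\Lambda_{n+e}}(\cM_\q)$. It contains the image of $W[[Y_1,\dots,Y_{n+e}]]$. Let $R_\q$ be the closed algebra generated by $A_\q$ and $R$.

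The image of the natural map $\iota:M=\cM_0\to\cM_\q$ generates $\cM_\q$ over $W\otimes\Lambda_{n+e}$. Hence $R\to R_\q$ is continuous. Let the $(M',A',R')$ be the primary quotients of the triples $(\cM_\q,A_\q,R_\q)$ given by Lemma \ref{lem_primary}. Property (1) is clear.

\emph{Step 4: the fibre decreases.} Since the $Y_j$ lie in $\m_{A'}$, the map $\iota$ induces a surjection from $k_{A'}\otimes_{k_A}F=k_{A'}^J$ onto the fibre of $M'$. Let $\mu_j\in M$, $j\in J$, be the images under $\pi$ of the standard basis vectors. They tend to $0$. By the choice of $g$, there is a relation $\sum_j a_j\mu_j=0$ with all $a_j\in\fa$ and some $a_j$ equal to $g$. The convergent sum $\sum_j(a_j/g)\iota(\mu_j)\in\cM_\q$ is killed by $g$, so it is zero. The residues of the $a_j/g$ therefore form a non-zero element of the kernel of our surjection. This proves (2).

\emph{Step 5: the noetherian case.} Let $\widehat A$ be the completion of $A[\fa/g]$ at the preimage of $\m_{A'}$. It is noetherian, of dimension at most $\dim A$. The map $\widehat A\to A'$ has dense and compact image, so it is onto. Assume that $A$ is a domain. Then $A[\fa/g]$ is an excellent domain, so $\widehat A$ is reduced. If $\dim A'=\dim A$, the preimage $\mathfrak p$ of $\n_{A'}$ is a minimal prime of $\widehat A$, and $h\mathfrak p=0$ for some $h\notin\mathfrak p$. As $h$ is injective on $M'$, the image of $\mathfrak p$ in $A'$ is zero. This proves (3).
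\end{proof}

\begin{cor}\label{cor_terminates}
Starting from a primary triple, finitely many applications of Proposition \ref{prop_blowup} lead to terminal triples only.
\end{cor}
\begin{proof}
Otherwise K\"onig's lemma gives an infinite branch. Embed its residue fields compatibly in $\overline\F_p$, and replace each fibre by its graded module for the augmentation ideal of $K$, tensored with $\overline\F_p$. The filtrations are separated, so (2) gives an infinite sequence of successive proper quotients of a finitely generated module over a polynomial ring. This is impossible.
\end{proof}

\subsection{Completing the proof}
Apply Lemma \ref{lem_primary} and Corollary \ref{cor_terminates} to $(M,R,R)$. By (1), all the resulting triples have $A'=R'$. By Lemma \ref{lem_terminal}, we are reduced to a primary triple in which $R/\n_R$ is noetherian. We treat this case, for all $K$ simultaneously, by induction on $\dim R/\n_R=s+1$. We may rename $K\times\Z_p^n$ as $K$.

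Lift a system of parameters $p,X_1,\dots,X_s$ of $R/\n_R$ to $R$. This embeds $B=\Z_p[[X_1,\dots,X_s]]$ in $R$, and $R=\n_R+\sum_j Br_j$ for finitely many $r_j$. Apply Corollary \ref{cor_terminates} to $(M,B,R)$, and let $(M',A',R')$ be one of the terminal triples. The subgroup $\n_{R'}+\sum_jA'r_j$ is closed, so by (1) it is all of $R'$. Hence $R'/\n_{R'}$ is finite over the noetherian ring $A'$.

If $\dim A'<s+1$, the induction hypothesis applies to $(M',R')$. (This does not happen when $s=0$.) Otherwise $A'$ is a domain by (3), and $M'\simeq A'^J$ by Lemma \ref{lem_terminal}. The ring $A'$ is finite over a power series subring $B'$, and embeds in a finite free $B'$-module. That embedding is bounded below, and so is its $J$-th power. Thus $(M',R')$ is standard. \qed

\section{Proof of Theorem \ref{thm_smooth}}\label{sec_smooth}
Let $R$ be the ring of $\GL_2(\Q_p)$-endomorphisms of $\Pi$ of norm at most $1$. Write $n(x)=\mat1x01$ and $\bar n(x)=\mat10x1$.

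\subsection{Weight spaces}
Let $\ell_1,\dots,\ell_t$ be the evaluations at $1$ on $\Pi=C(I,\Q_p)^t$, where $I$ acts by right translations. Every functional of norm at most $1$ on $\Pi$ has the form
\begin{equation}\label{eq_functional}
v\mapsto\sum_j\int_I\ell_j(hv)\,d\nu_j(h)
\end{equation}
for some $\Z_p$-valued measures $\nu_j$.

Let $\eta$ be a character of $\Gamma$ of finite order, and put $\OO=\Z_p[\eta]$, with uniformizer $\varpi$ and residue field $\F$. Let $W_\eta\subset\Pi_{\C}$ be the subspace on which every $\mat1b0d\in I$ acts by $\eta(d)$. It is isometric to $C(\Gamma\times\Z_p,\C)^t$. Namely, $v$ corresponds to $(\phi_j)$, where $\ell_j(gv)=\eta(\det g)\phi_j(x,z)$ for every $g\in I$ with first column $(x,pxz)$.

Let $\chi:\Gamma\to\Z_p[[T]]^\times$ be the character with $\chi(\exp p)=1+T$, and let $\chi_y$ be its specialization at $T=y$, for $\lvert y\rvert<1$. The functions $\chi_y(x)f(z)$ form a subspace $W_{\eta,y}\simeq C(\Z_p,\C)^t$ of $W_\eta$. It is stable under $R$ and under $U=\sum_{b=0}^{p-1}u_b$, where $u_b=\mat pb01$.

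For $a\in\Gamma$ and $\beta,c,d\in\Z_p$, consider the operator
\[[a,\beta,c,d]:\ f(z)\mapsto\chi(a+p\beta z)\,f\Big(\frac{c+dz}{a+p\beta z}\Big).\]
Write $h=\mat a\beta{pc}d\in I$. For $r\in R$, apply \eqref{eq_functional} to $\ell_i\circ r$. It shows that $r$ acts on $W_{\eta,y}$ by a $t\times t$ matrix whose entries are integrals, over $h$, of $\eta(\det h)[a,\beta,c,d]$ at $T=y$. For $U$ we apply \eqref{eq_functional} to $\ell_i\circ u_b$, and use
\[\bar n(pz)\,u_b=u_b\mat{1-pbz}{-b^2z}{p^2z}{1+pbz}.\]
The entries of $U$ are then sums over $b$ of integrals of $\eta(\det h)[a,\,p\beta-ab,\,c,\,p(d-bc)]$.

The measures do not depend on $y$. So these formulas define operators over $\OO[[T]]$. There $U$ commutes with $R$, because it does so at every $y$. We use the following estimate.

\begin{prop}[{\cite[Proposition 3.14]{LWX}}]\label{prop_LWX}
The coefficient of $\binom zm$ in $[a,\beta,c,d]\binom zn$ lies in $(p,T)^{\max(m-n,0)}$. If $p\mid d$, it lies in $(p,T)^{\max(m-\lfloor n/p\rfloor,0)}$.
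\end{prop}

For an integer $e\ge1$, let $\cS_e$ be the ring of series $G=\sum_{i\in\Z}a_iT^i$ with $a_i\in\OO$ and $i+e\,v_\varpi(a_i)\to\infty$ as $i\to-\infty$. Its norm is $\norm G=\max_i p^{-i-e\,v_\varpi(a_i)}$. This is the noetherian Banach ring $\OO[[T]]\langle\varpi/T^e\rangle[1/T]$, and $\cS_e/\varpi=\F((T))$.

Let $\cS$ be one of the rings $\cS_e$, $\F((T))$, or $\C$ with $T=y$ and $\lvert p\rvert<\lvert y\rvert<1$. Let $E(\cS)\subset C(\Z_p,\cS)^t$ be the Banach module with orthonormal basis $b_{m,j}$, where $b_{m,j}$ is $T^{\lfloor m/p\rfloor}\binom zm$ placed in the $j$-th coordinate. In the third case we denote it by $E_y$. Put $h_m=m-\lfloor m/p\rfloor$. By Proposition \ref{prop_LWX}, $R$ acts on $E(\cS)$, and the row of $U$ indexed by $(m,j)$ has norm at most $\norm T^{h_m}$. So $U$ is compact.

Let $\lambda$ be the convex polygon starting at $(0,0)$ whose slopes are the $h_m$, each repeated $t$ times. For $k\ge1$ we have
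\[\lambda(kpt)=k^2p(p-1)t/2,\]
and the slope of $\lambda$ on both sides of $kpt$ is $k(p-1)$.

Expanding in principal minors, we see that the Fredholm determinants of $U$ are the specializations of one series $\sum c_nX^n$, with $c_n\in(p,T)^{\lambda(n)}\OO[[T]]$. Hence their Newton polygons, normalized so that $T$ has valuation $1$, lie on or above $\lambda$. Moreover, for $\lvert p\rvert<\lvert y\rvert<1$,
\begin{equation}\label{eq_touch}
\lvert c_n(y)\rvert=\lvert y\rvert^{\lambda(n)}\quad\Longleftrightarrow\quad \operatorname{ord}_T(c_n\bmod\varpi)=\lambda(n).
\end{equation}

\subsection{The operator $U$ in characteristic $p$}
The next argument is due to Liu, Wan and Xiao, who treat definite quaternion algebras; see also \cite{LTXZ}. We include it because our $\Pi$ is abstract.

\begin{prop}\label{prop_touch}
The Newton polygon of $U$ on $E(\F((T)))$ meets $\lambda$ at $kpt$, for every $k\ge1$.
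\end{prop}
\begin{proof}
Let $\psi$ be a character of $\Gamma$ of order $p$, and define $y$ by $\chi_y(x)=x^{k-1}\psi(x)$. Then $v_p(y)=1/(p-1)$. Let $I_2\subset I$ be the subgroup of index $p$ in which the lower left entry is divisible by $p^2$. It has the character $\theta(g)=\psi(g_{11})\eta(\det g)$.

Let $\pi$ be the space of smooth vectors of $\Hom(\Sym^{k-1},\Pi_{\C})$. Its $\theta$-eigenspace $\pi^\theta$ has dimension $kpt$, by Frobenius reciprocity, and is stable under $U_\pi=\sum_bu_b$. Evaluation at a highest weight vector embeds $\pi^\theta$ in $W_{\eta,y}$ and carries $p^{k-1}U_\pi$ to $U$. The image $V$ consists of functions that are polynomial on each coset of $p\Z_p$. These are combinations of the $z^i\zeta^z$ with $\zeta^p=1$, whose $m$-th Mahler coefficients are $O(\lvert y\rvert^m)$. Thus $V\subset E_y$, and the lower bound on the Newton polygon gives
\begin{equation}\label{eq_det}
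v_p(\det U|_V)\ge\lambda(kpt)/(p-1)=k^2pt/2 .
\end{equation}

The element $w=\mat01{p^2}0$ maps $\pi^\theta$ onto the analogous space for the pair $(\eta\psi,\psi^{-1})$. The corresponding $V'$ satisfies \eqref{eq_det} as well. Let $z_p$ be the scalar matrix $p$. On $\pi^\theta$ we have
\[w^{-1}U_\pi w\,U_\pi=z_p\sum_{b,c=0}^{p-1}\bar n(p^2c)\,n(b/p)=z_p\sum_{b=0}^{p-1}n(b/p)\sum_{c=0}^{p-1}\psi(1-pbc)=p\,z_p.\]
Since $\Pi$ is unitary, the eigenvalues of $z_p$ on $\pi^\theta$ have valuation $1-k$. It follows that $v_p(\det U|_V)+v_p(\det U|_{V'})=k\cdot kpt$. So \eqref{eq_det} is an equality, and the Newton polygon on $E_y$ meets $\lambda$ at $kpt$.

If $kpt$ is a vertex of that polygon, \eqref{eq_touch} finishes the proof. Otherwise, by convexity, the whole side containing $kpt$ lies on $\lambda$, and we apply \eqref{eq_touch} to its two endpoints.
\end{proof}

\begin{prop}\label{prop_complete}
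Each finite slope of $U$ on $E(\F((T)))$ has multiplicity at most $2pt$. The finite slope subspaces span a dense subspace of $C(\Z_p,\F((T)))^t$.
\end{prop}
\begin{proof}
By Proposition \ref{prop_touch}, the first $kpt$ slopes are at most $k(p-1)$ and all the others are at least $k(p-1)$. So the slope $0$ occurs at most $pt$ times, and a slope in $((k-1)(p-1),k(p-1)]$ can only occupy positions in $((k-1)pt,(k+1)pt]$. This proves the first claim.

For the second we use exterior powers, as in the Hodge--Newton decomposition \cite{Ka}. Let $N_k$ be the part of slope at most $k(p-1)$, and let $n\ge kpt$ be its dimension. Between $kpt$ and $n$ the Newton polygon has slope $k(p-1)$, so it coincides with $\lambda$. Hence $\det U|_{N_k}$ has valuation $\lambda(n)$.

Let $\xi$ be the exterior product of an orthonormal basis of $N_k$. It is an eigenvector of $\bigwedge^nU$ with eigenvalue $\det U|_{N_k}$. The row of $\bigwedge^nU$ indexed by a set $J$ of pairs $(m,j)$ is divisible by $T^{h(J)}$, where $h(J)=\sum_{(m,j)\in J}h_m$. So $\xi\bmod T$ involves only sets with the minimal value $h(J)=\lambda(n)$. Each such set contains all the $(m,j)$ with $h_m<k(p-1)$. For these indices $\xi\wedge b_{m,j}\equiv0\bmod T$, which means that $b_{m,j}$ is congruent modulo $T$ to a vector of $N_k$. By successive approximation, $\bigcup_kN_k$ is dense in $E(\F((T)))$. The latter is dense in the space of continuous functions, by Mahler's theorem.
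\end{proof}

\subsection{Families of smooth vectors}
Fix a finite slope of $U$ on $E(\F((T)))$. Slope decompositions of a compact operator over a noetherian Banach--Tate ring extend from a point to a neighbourhood \cite[Appendix B]{AIP}, \cite[\S2]{JN}. The rings $\cS_e$ define a basis of neighbourhoods of the point $\varpi=0$. So for large $e$ there is a direct summand $\cV\subset E(\cS_e)$ that lifts the given slope subspace. It is projective of rank at most $2pt$, it is stable under $U$ and $R$, and $U$ is invertible on it.

For $\zeta\in\mu_{p^\infty}$ of large order we can specialize $\cV$ at $y=\zeta-1$. We get a subspace $\cV_y\subset E_y\subset\Pi_{\C}$ of dimension at most $2pt$, stable under $U$ and $R$.

\begin{lem}\label{lem_classical}
If the order of $\zeta$ is large enough, then $\cV_y$ consists of smooth vectors. In particular, $\cV_y\subset\Sigma$.
\end{lem}
\begin{proof}
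Since $\det U|_{\cV}$ is a unit of $\cS_e$, there is $a$ such that $\lvert\det U|_{\cV_y}\rvert\ge\lvert y\rvert^a$ for all these $y$. The eigenvalues of $U$ are integral. Therefore, when $\lvert y\rvert$ is close to $1$, the spectral radius of $U^{-1}$ on $\cV_y$ is less than $\lvert p\rvert^{-1}$.

Choose $j$ such that $\chi_y$ is trivial on $1+p^{j+1}\Z_p$, and put
\[L(f)=\sup\Big\{\frac{\norm{f(z)-f(z')}}{\lvert z-z'\rvert}\ \Big|\ z\ne z',\ z\equiv z'\bmod p^j\Big\}.\]
This seminorm is finite on $E_y$, where the Mahler coefficients decay exponentially. In the formula for $U$, the multipliers are constant on the cosets of $p^j\Z_p$ and the substitutions contract distances by $\lvert p\rvert$. Thus $L(Uf)\le\lvert p\rvert L(f)$. For $f\in\cV_y$ we get $L(f)\le\lvert p\rvert^nL(U^{-n}f)\to0$. So $f$ is locally constant, and so is $\chi_y(x)f(z)$.
\end{proof}

\subsection{Completing the proof}
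We first show that $\Sigma\cap W_\eta$ represents $W_\eta$ with constant $1+\epsilon$. We may assume that $(1+\epsilon)\lvert\varpi\rvert^{1/2}<1$. For $\cV$ as above and $f\in\cV$ of norm at most $1$, write
\[\Phi(x,z)=\chi(x)f(z)=\sum_{i\in\Z}\Phi_i(x,z)\,T^i,\qquad\Phi_i\in C(\Gamma\times\Z_p,\OO)^t.\]
Let $X\subset W_\eta$ be the set of all the $\Phi_i$ with $i\ge0$, for all slopes and all such $f$. We check the two assumptions of Lemma \ref{lem_approx}.

First, $X$ spans $C(\Gamma\times\Z_p,\F)^t$ modulo $\varpi$. Indeed, let $\mu$ be a $t$-tuple of $\F$-valued measures that kills $X$. The $\Phi_i$ with $i<0$ are divisible by $\varpi$. So the continuous functional $f\mapsto\int\chi(x)f(z)\,d\mu$ on $C(\Z_p,\F((T)))^t$ kills every finite slope subspace. By Proposition \ref{prop_complete} it is zero. Taking for $f$ the characteristic function of a compact open set in one coordinate, and using the injectivity of the Amice transform on $\Gamma$, we get $\mu=0$. Since $\OO$ is discretely valued, the $\OO$-span of $X$ is dense in $C(\Gamma\times\Z_p,\OO)^t$. Hence its $\OO_{\C}$-span is dense in the unit ball of $W_\eta$.

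Second, let $i\ge0$. Apply Theorem \ref{thm_FdM} to $\binom ai$ and integrate against an arbitrary $\OO$-valued measure on $\Z_p$. We find $c_\zeta\to0$, with $\lvert c_\zeta\rvert\le1+\epsilon$, such that the coefficient of $T^i$ in any $G\in\OO[[T]]$ is $\sum_\zeta c_\zeta G(\zeta-1)$. We may use only those $\zeta$ to which Lemma \ref{lem_classical} applies and for which $\lvert\zeta-1\rvert^{2e}\ge\lvert\varpi\rvert$. For $j<0$ we have $v_\varpi(\Phi_j)\ge\max(1,-j/e)$, so that $\norm{\Phi_j\cdot(\zeta-1)^j}\le\lvert\varpi\rvert^{1/2}$. Applying the formula to the non-negative part of $\Phi$, we obtain
\[\Big\lVert\Phi_i-\sum_\zeta c_\zeta\,\Phi|_{T=\zeta-1}\Big\rVert\le(1+\epsilon)\lvert\varpi\rvert^{1/2}<1.\]
Each $\Phi|_{T=\zeta-1}$ lies in $\cV_{\zeta-1}\subset\Sigma$ and has norm at most $1$. The bound does not depend on the slope, on $f$ or on $i$. Lemma \ref{lem_approx} now gives the claim about $W_\eta$.

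Finally, let $W$ be the space of vectors of $\Pi_{\C}$ fixed by $n(\Z_p)$. As a representation of $\mat100\Gamma$, it is a completed direct sum of copies of $C(\Gamma,\C)$. By Theorem \ref{thm_FdM}, the union of the $W_\eta$ represents $W$ with constant $1+\epsilon$. So $\Sigma\cap W$ represents $W$ with constant $(1+\epsilon)^2$. The set $\Sigma$ is stable under $\GL_2(\Q_p)$, which acts by isometries. The union of the spaces $\mat{p^j}001W$ contains all the smooth vectors, so it is dense in $\Pi_{\C}$. A last application of Lemma \ref{lem_approx} proves the theorem. \qed

\section{Further discussion}
Neither $m$ nor $c$ can be taken to be $1$ in Theorem \ref{thm_spectral}. This is shown by a non-zero nilpotent endomorphism, and by the regular representation of $\Z/p\Z$. The expansions are not unique, already for $C(\Z_p)$ \cite{FdM}.

The local condition in \eqref{hyp} was used only for (E2). Theorem \ref{thm_modular} therefore holds whenever (E1) and (E2) do.

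\subsection{Open questions}
Outside $\GL_2$, our argument does not control which eigenvalues appear in the expansions.

\begin{question}
Let the group in Corollary \ref{cor_cohomology} be compact at infinity, and let $i=0$. Can one take $m=1$? Can all the terms be taken to be classical eigenforms?
\end{question}

The local analog would be a $p$-adic Peter--Weyl theorem.

\begin{question}
Let $K$ be a compact $p$-adic Lie group. Is $C(K,\C)$ represented by the union of its smooth isotypic components?
\end{question}

\end{document}
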